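\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wA}{\widetilde A}
\newcommand{\wR}{\widetilde R}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\et}{\mathrm{\acute et}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\DR}{DR}

\title{Overconvergence of crystalline cohomology\\ for rigid-analytic spaces in characteristic $p$}
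\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the crystalline cohomology of a smooth proper rigid-analytic space over $k((t))$, or over a perfect non-archimedean field of characteristic $p$, is overconvergent. The result holds integrally, in families and with coefficients, and assumes nothing about formal models. We deduce a $p$-adic monodromy theorem for this cohomology, and attach to such spaces shtukas with a leg in characteristic $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Crystalline cohomology of rigid spaces: the overconvergence problem}

Let $k$ be a perfect field of characteristic $p$ and put $K=k((t))$. Let $\Lambda$ be the $p$-adic completion of $W(k)((t))$, and let $\Lambda^\dagger\subseteq\Lambda$ be the subring of series converging on some annulus $\rho<|t|<1$. A smooth proper rigid space $X$ over $K$ has crystalline cohomology groups $H^i_\cris(X/\Lambda)$. These are finite $\Lambda$-modules with a Frobenius $\varphi$ and a connection $\nabla$. Such a module is \emph{overconvergent} if it descends to $\Lambda^\dagger$ together with $\varphi$ and $\nabla$.

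Overconvergence is the equal characteristic counterpart of the de Rham condition on Galois representations. It is the hypothesis of the $p$-adic monodromy theorem, and a general $(\varphi,\nabla)$-module does not satisfy it. For algebraic $X$ it was established by Kedlaya \cite[\S7]{Ked00}. In mixed characteristic, Scholze \cite{Sch13} showed that cohomology is de Rham without any algebraicity assumption. The corresponding problem in equal characteristic is the following.
\begin{quote}
\emph{Is $H^i_\cris(X/\Lambda)$ overconvergent for every smooth proper rigid space $X$?}
\end{quote}
The semistable reduction conjecture predicts a positive answer. The two usual substitutes for that conjecture do not apply here.

\begin{example}
Kedlaya's proof passes to an alteration of $X$ with a proper semistable model. De Jong \cite{dJ96} finds this alteration by fibering $X$ in curves. However, a general rigid torus of dimension two has no non-constant meromorphic function. For rigid spaces one only has Temkin's local theorem \cite{Tem17}, which covers $X$ by spaces that are not proper.
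\end{example}

\begin{example}\label{ex:disc}
Motivic methods can handle non-proper pieces, provided that the disc is cohomologically trivial. In crystalline cohomology it is not. The form
\[
\omega=\sum_{n\ge0}t^{p^n}T^{p^n-1}dT
\]
defines a class on every closed disc of radius less than $|t|^{-1}$. Its primitive $\sum p^{-n}t^{p^n}T^{p^n}$ has unbounded denominators, because $t$ is a unit of $\Lambda$. So the class survives after inverting $p$ and after shrinking the disc.
\end{example}

\subsection{Main results}

From now on $K$ is either $k((t))$ or a perfect complete non-archimedean field of characteristic $p$. In the second case $\Lambda=W(K)$, and $\Lambda^\dagger$ consists of the $\sum p^n[x_n]$ for which $|x_n|$ grows at most exponentially.

We work over any affinoid $\Sp R$ that is \'etale over a closed polydisc. These affinoids cover every smooth rigid space. Section~\ref{sec:growth} attaches to $R$ a $p$-complete lift $\wR$ and an overconvergent subring $\wR^\dagger$. For $R=K$ they are $\Lambda$ and $\Lambda^\dagger$.

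\begin{theorem}\label{thm:main}
Let $X\to\Sp R$ be a smooth proper morphism of rigid spaces over $K$. Let $\cM$ be an overconvergent crystal on $X$ in the sense of Definition~\ref{def:crystal}, for example $\cM=\cO$. Then $H^i_\cris(X/\wR,\cM)$ contains a canonical finitely generated $\wR^\dagger$-submodule $H^i_\dagger(X/\wR,\cM)$ with the following properties.
\begin{enumerate}[(i)]
\item The map $H^i_\dagger(X/\wR,\cM)\otimes_{\wR^\dagger}\wR\to H^i_\cris(X/\wR,\cM)$ is an isomorphism.
\item For $\cM=\cO$ the submodule is functorial in $X$.
\item It is stable under the Gauss--Manin connection.
\item If $\cM$ is an overconvergent $F$-crystal, it is stable under $\varphi$, and $\varphi^*H^i_\dagger[1/p]\to H^i_\dagger[1/p]$ is an isomorphism.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:finite}. Taking $R=K$ and $\cM=\cO$ answers the question above. In this case we write $H^i_\dagger(X)$, and we obtain the following consequences in Section~\ref{sec:applications}.

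\begin{theorem}\label{thm:applications}
Let $X$ be a smooth proper rigid space over $K$.
\begin{enumerate}[(i)]
\item If $K=k((t))$, then $H^i_\dagger(X)$ is quasi-unipotent over the Robba ring.
\item If $K$ is perfect, then $H^i_\cris(X/W(K))$ modulo torsion is the completed stalk at $p=0$ of a canonical shtuka on $\cY_{[0,\infty)}$ with its leg at $p=0$.
\item If $C$ is a completed algebraic closure of $K$, there is a Galois-equivariant isomorphism
\[
H^i_\et(X_C,\Z_p)\cong\bigl(H^i_\dagger(X)\otimes_{\Lambda^\dagger}W(C)\bigr)^{\varphi=1}.
\]
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:main} rests on one estimate. Cover $X$ by affinoids and lift each of them. Modulo $p$, crystalline cohomology is computed by a complex of Banach spaces. By the open mapping theorem, solving an equation in this complex increases the order of the pole in $t$ by at most a constant. Solving it modulo $p^n$ should therefore produce poles of order $O(n)$, which is overconvergence. The work lies in gluing the lifts with the same growth. Divided power envelopes allow the order of the pole to be multiplied by a constant, which is too much for the iteration, so we remove them by a homotopy equivalence first.

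\begin{remark}[Related work]
For schemes, statements like Theorem~\ref{thm:main} are the subject of Berthelot's conjecture \cite{Ber86}; see \cite{Laz16} for a survey. Lazda--P\'al \cite{LP16} construct a $\Lambda^\dagger[1/p]$-valued cohomology for varieties over $k((t))$, and Ertl--Vezzani \cite{EV24} approach the conjecture through motives. We claim nothing new for schemes.

For rigid spaces in characteristic $p$, Le Bras--Vezzani \cite{LBV23} construct a cohomology theory with values in vector bundles on the Fargues--Fontaine curve. It is motivic and lives on $\cY_{(0,\infty)}$, where $p$ is invertible. Crystalline cohomology lives at the missing point $p=0$. We know of no earlier proof of its overconvergence for general smooth proper rigid spaces.

Our growth condition is a variant of the weak completion of Monsky--Washnitzer \cite{MW68}, phrased with bounded sets as in \cite{CCMT18}. Proposition~\ref{prop:noeth} is the analogue of Fulton's theorem \cite{Ful69}. The use of redundant coordinates to obtain functorial complexes is standard; compare \cite[\S13]{BMS18}.
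\end{remark}

\begin{remark}
Our coefficients are locally free crystals, so isocrystals without a locally free lattice are not covered. We also do not compare the shtuka of Theorem~\ref{thm:applications} with the bundle of \cite{LBV23}.
\end{remark}

\paragraph{Plan of the paper.}
Section~\ref{sec:growth} introduces the growth condition and proves the approximation lemma. Section~\ref{sec:morphisms} shows that the maps between divided power envelopes respect this condition. Section~\ref{sec:cohomology} proves Theorem~\ref{thm:main}, and Section~\ref{sec:applications} proves Theorem~\ref{thm:applications}.

\paragraph{Notations and conventions.}
\begin{itemize}
\item If $K=k((t))$, put $\Lambda^+=W(k)[[t]]$ and $\pi=t$. If $K$ is perfect, put $\Lambda^+=W(\cO_K)$ and $\pi=[\varpi]$ for a pseudo-uniformizer $\varpi$. In both cases $\Lambda$ is the $p$-adic completion of $\Lambda^+[1/\pi]$, and $\varphi$ is the Frobenius lift with $\varphi(\pi)=\pi^p$.
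\item Divided power (PD) ideals contain $p$, and their divided powers extend those of $(p)$. PD envelopes and their modules of PD differential forms are $p$-adically completed.
\item We use freely that ideals of affinoid algebras are closed, and Tate's acyclicity theorem \cite{BGR84}.
\end{itemize}

\section{Growth conditions}\label{sec:growth}

In this section we define the overconvergent part of a lifted affinoid algebra and show how to solve linear equations in it.

\subsection{Weight filtrations}

\begin{definition}
A \emph{weight filtration} on a $p$-complete $\Lambda$-module $M$ is an increasing sequence $(M_m)_{m\ge0}$ of $\Lambda^+$-submodules with $\pi^{-1}M_m\subseteq M_{m+1}$. It need not be exhaustive. For integers $m,c\ge0$ put
\[
M(m,c)=\Bigl\{\sum_{n\ge0}p^nx_n : x_n\in M_{m+cn}\Bigr\},\qquad M^\dagger=\bigcup_{m,c}M(m,c).
\]
A subset of $M$ is \emph{bounded} if it lies in some $M(m,c)$. An additive map is \emph{bounded} if it preserves bounded subsets. If $M$ is a ring, we require $1\in M_0$ and $M_mM_{m'}\subseteq M_{m+m'}$.
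\end{definition}

\begin{lemma}\label{lem:rules}
\begin{enumerate}[(i)]
\item If $y_n\in M(m+cn,c)$ for all $n$, then $\sum p^ny_n\in M(m,c)$.
\item In a ring, $M(m,c)\,M(m',c)\subseteq M(m+m',c)$.
\item An additive map $u\colon M\to N$ is bounded if, for some $e$, we have $u(M_m)\subseteq N(e(m+1),e)$ for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), expand and collect the finitely many terms carrying a given power of $p$. An additive map is $p$-adically continuous, so in (iii) part (i) gives $u(M(m,c))\subseteq N(e(m+1),e(c+1))$.
\end{proof}

\subsection{Charts and their thickenings}

A \emph{chart} is an affinoid $K$-algebra $A$ with \emph{coordinates} $T=(T_1,\dots,T_d)$, that is, with an \'etale map $\Sp A\to\Sp K\langle T\rangle$. By \cite[Proposition 1.7.1]{Hub96} it has a presentation
\[
A=K\langle x\rangle/(f_1,\dots,f_r),\qquad x=(T,y_1,\dots,y_r),\qquad \det(\partial f_i/\partial y_j)\in A^\times.
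\]
We scale the $f_i$ so that they lie in $\cO_K\langle x\rangle$.

Let $P_0=\Lambda^+\langle x\rangle$ be the $(p,\pi)$-adic completion of $\Lambda^+[x]$. Let $P$ be the $p$-adic completion of $P_0[1/\pi]$, and put $P_m=\pi^{-m}P_0$. Since $P_0/p=\cO_K\langle x\rangle$ injects into $P/p=K\langle x\rangle$, we have $P_m\cap pP=pP_m$. Choose lifts $\widetilde f_i\in P_0$ and put
\[
\wA=P/(\widetilde f_1,\dots,\widetilde f_r),\qquad \wA_m=\text{image of }P_m.
\]
We call $\wA$ a \emph{lift} of $A$. By the Jacobian condition, the $f_i$ are part of a regular system of parameters at every point of $\Sp A$. Hence the Koszul complex of the $\widetilde f_i$ is acyclic modulo $p$ outside degree $0$. It follows that $\wA$ is $p$-torsion-free and $p$-complete, with $\wA/p=A$. The image of $\wA_0$ in the Banach space $A$ is open and norm-bounded.

\begin{definition}
A \emph{thickening} of $A$ is a ring $B=\wA\{\xi\}$, the $p$-completed PD polynomial algebra over a lift $\wA$ in finitely many variables $\xi$, possibly none. Its weight filtration is
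\[
B_m=\sum_{|\alpha|\le m}\wA_{m-|\alpha|}\,\xi^{[\alpha]}.
\]
We write $J$ for the PD ideal $\ker(B\to A)$, and $J^\dagger=J\cap B^\dagger$.
\end{definition}

\begin{lemma}\label{lem:saturation}
Let $B$ be a thickening. There is a constant $c_0$ such that
\[
B(m,c)\cap pB\subseteq pB(m+c,c)\qquad\text{for all $m\ge0$ and $c\ge c_0$.}
\]
Moreover $B^\dagger/p^n=B/p^n$ for all $n$.
\end{lemma}

\begin{proof}
Suppose that $g\in P_0$ maps to zero in $A$. Apply the open mapping theorem to $K\langle x\rangle^r\to(f_1,\dots,f_r)$. It gives $c_0$, independent of $g$, and $h_i\in P_{c_0}$ with
\[
g-\sum h_i\widetilde f_i\in P_{c_0}\cap pP=pP_{c_0}.
\]
Scaling by powers of $\pi$ and arguing coefficientwise, we get $B_m\cap pB\subseteq pB_{m+c_0}$.

Now let $z=\sum p^nx_n\in pB$ with $x_n\in B_{m+cn}$. Then $x_0\in pB_{m+c}$, and
\[
z/p=(x_0/p+x_1)+\sum_{n\ge1}p^nx_{n+1}\in B(m+c,c).
\]
In particular $B^\dagger/p\to B/p$ is injective. It is surjective because $\bigcup B_m$ surjects onto $B/p$. The case of $p^n$ follows by induction.
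\end{proof}

\begin{lemma}\label{lem:pd}
Let $B$ be a thickening.
\begin{enumerate}[(i)]
\item Let $\eta_1,\dots,\eta_r\in J^\dagger$, and let $e_\beta\in B(m(|\beta|+1),c)$ for $\beta\in\mathbb N^r$, with $m$ and $c$ fixed. Then $\sum e_\beta\eta^\beta$ converges $p$-adically to an element of $B^\dagger$.
\item The ideal $J^\dagger$ lies in the Jacobson radical of $B^\dagger$.
\item For $\eta\in J^\dagger$ there is $e$ such that $\eta^{[n]}\in B(en,e)$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\eta_j^p\in pB\cap B^\dagger=pB^\dagger$. Put $n(\beta)=\sum_j\lfloor\beta_j/p\rfloor$. After increasing $m$ and $c$, we have $\eta^\beta\in p^{n(\beta)}B(m|\beta|,c)$. Since $|\beta|\le p(n(\beta)+r)$, Lemma~\ref{lem:rules} applies.

(ii) Apply (i) to the geometric series.

(iii) By Lemma~\ref{lem:saturation}, $\eta$ is a finite sum of terms $a\xi^{[\alpha]}\in B_m$ with $\alpha\ne0$, and of one term $pz$ with $z\in B(m,c)$, for suitable $m,c$. The $n$-th divided power of $a\xi^{[\alpha]}$ is an integer multiple of $a^n\xi^{[n\alpha]}\in B_{mn}$. That of $pz$ is $(p^n/n!)z^n\in B(mn,c)$. Conclude with the formula $(u+v)^{[n]}=\sum u^{[j]}v^{[n-j]}$.
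\end{proof}

\subsection{The approximation lemma}

We say that a module with a weight filtration is \emph{of Banach type} if it is a finite direct sum of lifts of charts. For such $M$ we have $M_m=\pi^{-m}M_0$, and $M/p$ is a Banach space over $K$. A bounded $\Lambda$-linear map between two such modules is continuous modulo $p$.

\begin{lemma}\label{lem:approx}
Let $u\colon M\to N$ be a bounded $\Lambda$-linear map between modules of Banach type. Let $Z\subseteq N^\dagger$ be a subgroup containing $u(M^\dagger)$ such that $N^\dagger/Z$ is $p$-torsion-free. Assume that the image of $M/p\to N/p$ is closed and contains the reduction of $Z$. Then $Z=u(M^\dagger)$.
\end{lemma}

\begin{proof}
For all sufficiently large $c$, the following three statements hold:
\begin{itemize}
\item the inclusion of Lemma~\ref{lem:saturation} holds for $N$;
\item $u(M_0)\subseteq N(c,c)$;
\item every element of $N_0\cap(u(M)+pN)$ lies in $u(M_c)+pN$.
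\end{itemize}
The last one is the open mapping theorem. The last two can be scaled by $\pi^{-m}$, since $u$ is $\Lambda$-linear.

Let $z\in Z$, and fix such a $c$ with $z\in N(m,c)$ for some $m$. There is $y_0\in M_{m+c}$ with $u(y_0)\equiv z\pmod p$. Then $z-u(y_0)\in N(m+2c,c)\cap pN$, so
\[
z=u(y_0)+pz_1,\qquad z_1\in Z\cap N(m+3c,c).
\]
Repeat this with the same $c$. We obtain $y_n\in M_{m+c+3cn}$ with $z=u(\sum p^ny_n)$, and $\sum p^ny_n\in M(m+c,3c)$.
\end{proof}

\begin{corollary}\label{cor:nakayama}
Let $G$ be a complex of modules of Banach type with bounded $\Lambda$-linear differentials. If $H^i(G/p)=0$, then $H^i(G^\dagger)=0$ and $H^i(G)=0$.
\end{corollary}

\begin{proof}
The image of $G^{i-1}/p\to G^i/p$ is the kernel of a continuous map, hence closed. Apply Lemma~\ref{lem:approx} with $Z$ the group of cocycles in $(G^i)^\dagger$. For $G$, use the same iteration without estimates.
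\end{proof}

\begin{proposition}\label{prop:noeth}
The ring $\wA^\dagger$ is noetherian, and $\wA^\dagger\to\wA$ is faithfully flat.
\end{proposition}

\begin{proof}
Let $I$ be an ideal of $\wA^\dagger$ and put $I'=I[1/p]\cap\wA^\dagger$. Choose $g_1,\dots,g_l\in I'$ whose reductions generate the image of $I'$ in $A$. Lemma~\ref{lem:approx}, applied to $(g_j)\colon\wA^l\to\wA$ and $Z=I'$, shows that they generate $I'$. Hence $p^nI'\subseteq I$ for some $n$. The module $I/p^nI'$ is contained in a finite module over the noetherian ring $\wA^\dagger/p^n=\wA/p^n$. So $I$ is finitely generated.

Finally, $p$ lies in the Jacobson radical of $\wA^\dagger$, and $\wA$ is its $p$-adic completion.
\end{proof}

\section{Morphisms of thickenings}\label{sec:morphisms}

In this section we show that a map between thickenings is bounded as soon as it sends the coordinates to overconvergent elements.

\subsection{Existence of lifts}

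We first ignore growth conditions.

\begin{lemma}\label{lem:lift}
Let $A$ be a chart with coordinates $T$. Let $(B',J')$ be a $p$-complete PD $\Lambda$-algebra and $g\colon A\to B'/J'$ a $K$-algebra map. Every choice of lifts of the $g(T_i)$ extends uniquely to a $\Lambda$-algebra map $\wA\to B'$ lifting $g$.
\end{lemma}

\begin{proof}
The map $K[T]\to A$ is flat, and its relative Frobenius $A\otimes_{K[T],F}K[T]\to A$ is an isomorphism. For $K[T]\to K\langle T\rangle$ this holds because $[K:K^p]<\infty$, and for $K\langle T\rangle\to A$ because that map is \'etale. In particular the cotangent complex of $K[T]\to A$ vanishes.

The chosen lifts make $B'$ a $\Lambda[T]$-algebra. Since $J'$ has divided powers, the Frobenius of $B'/p$ factors through a map $F'\colon B'/J'\to B'/p$. The formula $a^ph\mapsto F'(g(a))h$, for $a\in A$ and $h\in K[T]$, defines the unique $K[T]$-algebra map $A\to B'/p$ lifting $g$. It lifts uniquely modulo every $p^n$, because $\Lambda[T]/p^n\to\wA/p^n$ is flat with vanishing cotangent complex.
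\end{proof}

\subsection{Boundedness of lifts}

Let $\sigma$ be the identity or $\varphi$. Let $B'$ be a thickening of a chart $A'=K\langle x'\rangle/(f')$, and write $P'_0=\Lambda^+\langle x'\rangle$.

\begin{lemma}\label{lem:substitution}
Let $b_1,\dots,b_n\in B'^\dagger$ have power-bounded images $\bar b_i$ in $A'$. Then there is a bounded $\sigma$-semilinear ring map $\mathrm{ev}_b\colon P\to B'$ with $x_i\mapsto b_i$, lifting the continuous $\sigma$-semilinear map $K\langle x\rangle\to A'$, $x_i\mapsto\bar b_i$.
\end{lemma}

\begin{proof}
Power-bounded elements of $A'$ are integral over $\cO_K\langle x'\rangle$ \cite[6.3.4, Proposition 1]{BGR84}. So there are monic polynomials $q_i\in P'_0[x_i]$ with $q_i(b_i)\in J'$. After replacing $q_i$ by $q_i^p$, we have $q_i(b_i)\in pB'\cap B'^\dagger=pB'^\dagger$.

Division by a monic polynomial extends to $P'_0\langle x\rangle$ by continuity. Hence
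\[
P'_0\langle x\rangle/(q_1^N,\dots,q_n^N)=P'_0[x]/(q_1^N,\dots,q_n^N),
\]
and this ring is free over $P'_0$ on the $x^\alpha q^\beta$ with $\alpha_i<\deg q_i$ and $\beta_i<N$. Evaluation at $b$ maps it to $B'/p^N$. In the limit we get a ring map
\[
P'_0\langle x\rangle\to B',\qquad h\mapsto\sum_{\alpha,\beta}h_{\alpha\beta}\,b^\alpha q(b)^\beta,\qquad h_{\alpha\beta}\in P'_0.
\]
There are $m,c$, independent of $h$, such that the term of index $(\alpha,\beta)$ lies in $p^{|\beta|}B'(m+c|\beta|,c)$. Thus the image lies in $B'(m,c)$. Modulo $J'$ the map is continuous evaluation at $\bar b$, since the latter also kills the $q_i$.

Compose with the map $P_0\to P'_0\langle x\rangle$ given by $\sigma$ on coefficients, then invert $\pi$ and complete. The result sends $P_j$ into $B'(m+pj,c)$, so it is bounded.
\end{proof}

\begin{proposition}\label{prop:bounded}
Let $B=\wA\{\xi\}$ be a thickening of a chart $A$ with coordinates $T$. Let $\psi\colon B\to B'$ be a $\sigma$-semilinear ring map lifting a continuous map $g\colon A\to A'$. If all $\psi(T_i)$ and $\psi(\xi_j)$ lie in $B'^\dagger$, then $\psi$ is bounded.
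\end{proposition}

\begin{proof}
We first show that $\psi(y_j)\in B'^\dagger$. Choose lifts $y'_j\in B'^\dagger$ of the $g(y_j)$, and put $b=(\psi(T),y')$. The divided derivatives $\partial_y^{[\alpha]}$ preserve $P_0$. By Lemma~\ref{lem:substitution}, the entries of all the vectors $\mathrm{ev}_b(\partial_y^{[\alpha]}\widetilde f)$ therefore lie in a single bounded set. We want to solve
\begin{equation}\label{eq:newton}
\sum_\alpha\mathrm{ev}_b(\partial_y^{[\alpha]}\widetilde f)\,\epsilon^\alpha=0,\qquad \epsilon\in(J'^\dagger)^r.
\end{equation}
The constant term has entries in $J'^\dagger$. The linear term is invertible over $A'$, hence over $B'^\dagger$ by Lemma~\ref{lem:pd}(ii). So the equation can be rewritten as
\[
\epsilon=\eta+\sum_{|\alpha|\ge2}c_\alpha\epsilon^\alpha,
\]
where $\eta\in(J'^\dagger)^r$ and the entries of all $c_\alpha$ lie in one set $B'(m,c)$.

Treating $\eta$ as a formal variable, this has a power series solution $\sum_{\beta\ne0}e_\beta\eta^\beta$. By induction on $|\beta|$, the entries of $e_\beta$ are integer polynomials of degree at most $|\beta|-1$ in the entries of the $c_\alpha$. They thus lie in $B'(m|\beta|,c)$. By Lemma~\ref{lem:pd}(i), the series converges to a solution $\epsilon$ of \eqref{eq:newton}.

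The ring map $P\to B'$, $h\mapsto\sum\mathrm{ev}_b(\partial_y^{[\alpha]}h)\epsilon^\alpha$, now factors through $\wA$. It lifts $g$ and sends $T$ to $\psi(T)$, so it equals $\psi|_{\wA}$ by Lemma~\ref{lem:lift}. Hence $\psi(y)=y'+\epsilon$ has entries in $B'^\dagger$.

By Lemma~\ref{lem:lift} for the chart $K\langle x\rangle$, the composite $P\to\wA\to B'$ equals $\mathrm{ev}_{\psi(x)}$. So $\psi(\wA_m)\subseteq B'(e+pm,e)$ for some $e$ and all $m$. By Lemma~\ref{lem:pd}(iii), we may increase $e$ so that $\psi(\xi^{[\alpha]})\in B'(e|\alpha|,e)$ for all $\alpha$. Lemma~\ref{lem:rules}(iii) finishes the proof.
\end{proof}

The module $\Omega^1_{B/\Z_p}$ is free on the $dT_i$, the $d\xi_j$, and $dt$ if $K=k((t))$. We use this basis to put weight filtrations on all modules of forms.

\begin{lemma}\label{lem:forms}
The de Rham differential of a thickening is bounded. A map $\psi$ as in Proposition~\ref{prop:bounded} induces bounded maps on forms.
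\end{lemma}

\begin{proof}
The partial derivatives of $P$ with respect to $x$ and $t$ send $P_m$ into $P_{m+1}$. On $\wA$, the relations $d\widetilde f_i=0$ express the $dy_j$ in the basis above. The coefficients lie in $\wA^\dagger$ by Lemma~\ref{lem:pd}(ii). So the derivatives of $\wA$ send $\wA_m$ into $\wA(m+e,e)$ for some $e$, while $\partial/\partial\xi_j$ lowers the weight. This gives the first claim. It also shows that $\psi$ sends the basis to overconvergent forms, which gives the second.
\end{proof}

\subsection{Frames}

Fix a chart $R$ with coordinates $s$ and a lift $\wR$. A \emph{relative chart} is an affinoid $R$-algebra $A$ having a system of coordinates of the form $(s,T')$. A \emph{frame} of $A$ is a family $(a_\lambda)_{\lambda\in E}$ in $A$ which has such a $T'$ as a subfamily.

Given a frame, consider the $p$-complete PD $\wR$-algebras $(B',J')$ with an $R$-algebra map $A\to B'/J'$ and lifts $\widetilde a_\lambda\in B'$ of the images of the $a_\lambda$. By Lemma~\ref{lem:lift} there is an initial one, namely
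\[
D(A,E)=\wA\{\xi_\lambda\},\qquad \widetilde a_\lambda=\tau_\lambda+\xi_\lambda.
\]
Here $\lambda$ runs through the indices outside $T'$, and $\tau_\lambda\in\wA^\dagger$ is any lift of $a_\lambda$. The members of $T'$ are lifted by the corresponding coordinates of $\wA$.

The rules $s\mapsto s^p$ and $\widetilde a_\lambda\mapsto\widetilde a_\lambda^{\,p}$ define compatible endomorphisms $\varphi$ of $\wR$ and $D(A,E)$ lifting the Frobenius of $R$ and $A$. The construction is functorial for maps of framed relative charts, compatibly with $\varphi$.

\begin{corollary}\label{cor:frames}
For finite frames, $D(A,E)$ is a thickening whose bounded sets do not depend on the choices made. The structure map from $\wR$, the endomorphism $\varphi$, and the maps induced by maps of framed relative charts are bounded.
\end{corollary}

\begin{proof}
Each of these maps, and the identity for two sets of choices, sends $s$ and the $\widetilde a_\lambda$ to overconvergent elements. By Proposition~\ref{prop:bounded} it is bounded on $\wA$. It therefore sends $\xi_\lambda=\widetilde a_\lambda-\tau_\lambda$ to an overconvergent element, and the proposition applies again.
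\end{proof}

\section{Overconvergent crystalline cohomology}\label{sec:cohomology}

In this section $X\to\Sp R$ is smooth and proper. The space $X$ is covered by relative charts \cite[Corollary 1.6.10]{Hub96}. An affinoid open in a relative chart is a relative chart with the same coordinates. Since $X$ is separated, this applies to finite intersections.

\subsection{Crystals and their cohomology}

A \emph{crystal} $\cM$ on $X$ is a compatible system of finite locally free crystals on the schemes $\Spec A$ over $\Z_p$, for $\Sp A\subseteq X$ affinoid open. It is an \emph{$F$-crystal} if it is given an isogeny $F^*\cM\to\cM$. Its value $\cM(B)$ on a thickening is a finite projective $B$-module with an integrable connection. Its values on the rings $A$ form a vector bundle with connection $\overline\cM$ on $X$.

\begin{definition}\label{def:crystal}
An \emph{overconvergent crystal} is a crystal $\cM$ together with, for every thickening $B$ of a chart of $X$, a finite projective $B^\dagger$-submodule $\cM^\dagger(B)\subseteq\cM(B)$ such that:
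\begin{enumerate}[(a)]
\item $\cM^\dagger(B)\otimes_{B^\dagger}B=\cM(B)$;
\item the connection sends $\cM^\dagger(B)$ into $\cM^\dagger(B)\otimes(\Omega^1_{B/\Z_p})^\dagger$;
\item every bounded $\Lambda$-algebra map $B\to B'$ lifting a restriction map identifies $\cM^\dagger(B)\otimes B'^\dagger$ with $\cM^\dagger(B')$.
\end{enumerate}
For an \emph{overconvergent $F$-crystal} we also ask that $\cM^\dagger(B)$ be stable under the endomorphism attached to any bounded $\varphi$-semilinear lift to $B$ of the Frobenius of $A$.
\end{definition}

The structure sheaf, with $\cO^\dagger(B)=B^\dagger$, is an example by Lemma~\ref{lem:forms}.

For a framed relative chart of $X$, put $D=D(A,E)$ and
\[
\DR(A,E)=\cM(D)\otimes_D\Omega^\bullet_{D/\wR}.
\]
For the subframe $T'$ we have $D(A,T')=\wA$. The complex $\DR(A,E)$ is the completed tensor product of $\DR(A,T')$ with the de Rham complex of $\Z_p\{\xi\}$. The PD Poincar\'e lemma thus shows that
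\begin{equation}\label{eq:poincare}
\DR(A,T')\longrightarrow\DR(A,E)
\end{equation}
is an $\wR$-linear homotopy equivalence. The retraction sets $\xi=0$. The homotopy is built, one variable at a time, from $\xi^{[n]}d\xi\mapsto\xi^{[n+1]}$.

If $E=A$ is the family of all elements, then $D(A,A)$ is the PD envelope of $\wR[x_a:a\in A]\to A$. So $\DR(A,A)$ is the standard functorial complex computing the crystalline cohomology of $\cM$ on $\Spec A$ over $\wR$ \cite[Tag 07LG]{Stacks}. By \eqref{eq:poincare}, the natural map
\[
\DR(A,A)/p\longrightarrow\overline\cM(A)\otimes\Omega^\bullet_{A/R}
\]
is a quasi-isomorphism. By Tate's theorem and $p$-completeness, $A\mapsto\DR(A,A)$ therefore satisfies descent on relative charts. Its hypercohomology on $X$ is, by definition, $H^*_\cris(X/\wR,\cM)$.

\subsection{The \v Cech--de Rham complex}

From now on $\cM$ is overconvergent. A \emph{framed cover} of $X$ consists of:
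\begin{itemize}
\item a finite cover by relative charts $U_j$ on which $\overline\cM$ is free;
\item a finite family $(a_\lambda)_{\lambda\in E}$ of functions, each defined on an open subspace of $X$;
\item subsets $E_j\subseteq E$ such that the $a_\lambda$ with $\lambda\in E_j$ are defined on $U_j$ and form a frame there.
\end{itemize}
A \emph{refinement} refines the cover and enlarges the frames. Any two framed covers have a common refinement.

For a non-empty set $I$ of indices put $A_I=\cO(\bigcap_{j\in I}U_j)$ and $E_I=\bigcup_{j\in I}E_j$. Let $G$ be the total complex of the alternating \v Cech complex of
\[
I\longmapsto\DR(A_I,E_I).
\]
It has finitely many non-zero terms. The maps $\DR(A_I,E_I)\to\DR(A_I,A_I)$ are quasi-isomorphisms, compatible in $I$. Hence $G$ computes $H^*_\cris(X/\wR,\cM)$, and $G/p$ computes the de Rham cohomology of $\overline\cM$ over $R$.

By Lemma~\ref{lem:pd}(ii), each $\cM^\dagger(D(A_I,E_I))$ is free. A choice of bases gives weight filtrations on the terms of $G$, whose bounded sets are independent of this choice. The differentials are bounded by Corollary~\ref{cor:frames} and Lemma~\ref{lem:forms}. We obtain a subcomplex $G^\dagger\subseteq G$ of $\wR^\dagger$-modules.

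Let $\mathcal B$ be the additive category of finite direct sums of the modules $D(A,E)$ with $E$ finite, and bounded $\wR$-linear maps. Let $\mathcal B_0$ be the full subcategory of sums without PD variables. Its objects are of Banach type, and it contains $\wR$.

\begin{proposition}\label{prop:banach}
The complex $G$ is homotopy equivalent in $\mathcal B$ to a finite complex with terms in $\mathcal B_0$.
\end{proposition}

\begin{proof}
Since $\mathcal B_0$ is a full additive subcategory, the complexes with this property form a triangulated subcategory of the homotopy category of $\mathcal B$.

It contains each $\DR(A_I,E_I)$. Indeed, choose a basis of $\cM^\dagger(D(A_I,E_I))$ coming from the lift $\wA_I$. Then the inclusion \eqref{eq:poincare} and its retraction do not increase weights, and the homotopy increases them by at most one.

The filtration of $G$ by \v Cech degree is finite and termwise split. Its graded pieces are finite sums of shifts of these complexes.
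\end{proof}

\subsection{Finiteness and descent}\label{sec:finite}

\begin{theorem}\label{thm:finite}
Each $H^i(G^\dagger)$ is a finite $\wR^\dagger$-module, and $H^i(G^\dagger)\otimes_{\wR^\dagger}\wR\to H^i(G)$ is an isomorphism.
\end{theorem}

\begin{proof}
A homotopy equivalence in $\mathcal B$ induces one on overconvergent parts and one modulo $p$. By Proposition~\ref{prop:banach} we may therefore assume that $G$ has terms in $\mathcal B_0$. By Kiehl's theorem \cite{Kie67}, the cohomology groups of a coherent sheaf on $X$ are finite $R$-modules. The Hodge--de Rham spectral sequence then shows that each $H^i(G/p)$ is a finite $R$-module.

Choose $j$ with $H^i(G/p)=0$ for all $i>j$. Corollary~\ref{cor:nakayama} gives $H^{j+1}(G^\dagger)=0$. By Lemma~\ref{lem:saturation} the sequence
\[
0\to G^\dagger\xrightarrow{\,p\,}G^\dagger\to G/p\to0
\]
is exact, so $H^j(G^\dagger)\to H^j(G/p)$ is surjective. Lift finitely many generators of $H^j(G/p)$ to cocycles in $G^\dagger$. They define a bounded map $\wR^l[-j]\to G$. Its cone $G_1$ again has terms in $\mathcal B_0$. The cohomology of $G_1/p$ is finite over $R$ and vanishes in degrees greater than $j-1$.

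After $\nu$ such steps we obtain a finite complex $Q$ of finite free $\wR$-modules with bounded differentials, and a bounded map $Q\to G$. Its cone $G_\nu$ satisfies $H^i(G_\nu/p)=0$ for $i>j-\nu$. By Corollary~\ref{cor:nakayama}, both $G_\nu^\dagger$ and $G_\nu$ are acyclic in these degrees. Given $i$, take $\nu>j-i+1$. Then
\[
H^i(Q^\dagger)\cong H^i(G^\dagger)\qquad\text{and}\qquad H^i(Q)\cong H^i(G).
\]
Since $Q=Q^\dagger\otimes_{\wR^\dagger}\wR$, both claims follow from Proposition~\ref{prop:noeth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:finite} and faithful flatness, $H^i(G^\dagger)\to H^i(G)$ is injective. Define $H^i_\dagger(X/\wR,\cM)$ as its image. Then (i) holds.

A refinement of framed covers induces a bounded map of \v Cech complexes, by Corollary~\ref{cor:frames}. This gives an inclusion between the two submodules. It becomes an isomorphism over $\wR$, so it is an equality. Thus $H^i_\dagger$ is independent of the framed cover.

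(ii) Let $h\colon X'\to X$ be a morphism over $R$. Choose a framed cover of $X'$ that refines the preimage of the cover of $X$ and whose frames contain the $h^*a_\lambda$. The resulting map of \v Cech complexes is bounded and computes $h^*$.

(iii) Form $G_{\mathrm{abs}}$ in the same way as $G$, using forms over $\Z_p$. Filter it by the degree in $\Omega^1_{\wR/\Z_p}$. The Gauss--Manin connection is the boundary map of
\[
0\to\Omega^1_{\wR/\Z_p}\otimes G[-1]\to G_{\mathrm{abs}}/\mathrm{Fil}^2\to G\to0.
\]
All differentials are bounded by Lemma~\ref{lem:forms} and Definition~\ref{def:crystal}(b). Our bases split the sequence termwise, so it stays exact on overconvergent parts. Hence the boundary map sends $H^i_\dagger$ into $(\Omega^1_{\wR/\Z_p})^\dagger\otimes H^i_\dagger$.

(iv) The Frobenius of $G$ is bounded by Corollary~\ref{cor:frames}, so it preserves $H^i_\dagger$. The map $\varphi\colon\wR\to\wR$ is finite free. By faithful flatness it remains to show that $\varphi^*G\to G$ is a quasi-isomorphism after inverting $p$. The \v Cech filtration and \eqref{eq:poincare} reduce this to the complexes $N\otimes\Omega^\bullet_{\wA/\wR}$, where $N=\cM(\wA)$.

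Here we use the argument of \cite[\S8]{BO78}. The map factors as
\[
\varphi_{\wR}^*\bigl(N\otimes\Omega^\bullet_{\wA/\wR}\bigr)\longrightarrow L:=(\varphi_{\wA}^*N)\otimes\Omega^\bullet_{\wA/\wR}\longrightarrow N\otimes\Omega^\bullet_{\wA/\wR}.
\]
The second arrow is an isogeny by assumption. The first is divisible by $p^n$ in degree $n$, so it lands in the subcomplex
\[
(\eta_pL)^n=\{z\in p^nL^n:dz\in p^{n+1}L^{n+1}\}.
\]
Division by $p^n$ gives a quasi-isomorphism from $\eta_pL/p$ to $H^\bullet(L/p)$ with its Bockstein differential \cite[Proposition 6.12]{BMS18}. The composite map from the source modulo $p$ to $H^\bullet(L/p)$ is the inverse Cartier operator. It is an isomorphism, because $T'$ is a $p$-basis of $A$ over $R$. By $p$-completeness the first arrow is a quasi-isomorphism onto $\eta_pL$, and $(\eta_pL)[1/p]=L[1/p]$.
\end{proof}

\section{Applications}\label{sec:applications}

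In this section we prove Theorem~\ref{thm:applications}. We take $R=K$ and $\cM=\cO$. The ring $\Lambda^\dagger$ is a discrete valuation ring with uniformizer $p$.

\subsection{The monodromy theorem}

Let $K=k((t))$, and let $\mathcal R\supseteq\Lambda^\dagger[1/p]$ be the Robba ring. The theorem of Andr\'e, Kedlaya and Mebkhout \cite{And02,Ked04,Meb02} concerns a finite free $\mathcal R$-module $V$ with a connection and a horizontal isomorphism $\varphi^*V\cong V$. It says that $V$ is \emph{quasi-unipotent}: over the Robba ring of some finite separable extension of $K$, it is a successive extension of trivial connections.

\begin{proof}[Proof of Theorem~\ref{thm:applications}(i)]
By Theorem~\ref{thm:main}, $V=H^i_\dagger(X)\otimes_{\Lambda^\dagger}\mathcal R$ is finite free, with a connection and an isomorphism $\varphi^*V\cong V$. The isomorphism is horizontal, because $\varphi$ acts on the filtered complex $G_{\mathrm{abs}}$.
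\end{proof}

\begin{remark}
For finite $k$, the construction of \cite{Mar08} therefore attaches a Weil--Deligne representation to $H^i_\cris(X/\Lambda)$. Its dimension is the crystalline Betti number of $X$.
\end{remark}

\subsection{Shtukas with a leg in characteristic \texorpdfstring{$p$}{p}}

Let $K$ be perfect and put $\cY_{[0,\infty)}=\Spa W(\cO_K)\setminus V([\varpi])$. The local ring of this space at $p=0$ is $\Lambda^\dagger$, and $\varphi$ maps $\cY_{[0,\rho]}$ isomorphically onto $\cY_{[0,p\rho]}$ \cite[Lecture 12]{SW20}. A \emph{shtuka with its leg at $p=0$} is a vector bundle $\mathcal V$ on $\cY_{[0,\infty)}$ with an isomorphism $\varphi^*\mathcal V\cong\mathcal V$ over $\cY_{(0,\infty)}$ that is meromorphic along $p=0$.

\begin{proof}[Proof of Theorem~\ref{thm:applications}(ii)]
Choose a basis of $H^i_\dagger(X)$ modulo torsion. The matrix of $\varphi$ has entries in $\Lambda^\dagger$, and its determinant is a power of $p$ times a unit. So, for small $\rho$, this matrix is defined on $\cY_{[0,\rho]}$ and invertible on $\cY_{(0,\rho]}$. It gives a free bundle $\mathcal V$ on $\cY_{[0,p\rho]}$ with an isomorphism $\varphi^*\mathcal V\cong\mathcal V$ over $\cY_{(0,\rho]}$.

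The translates of $\cY_{(0,\rho]}$ under $\varphi$ exhaust $\cY_{(0,\infty)}$. Hence these data extend uniquely to a shtuka, which depends only on its germ at $p=0$. Theorem~\ref{thm:main}(i) identifies its completed stalk.
\end{proof}

\subsection{\'Etale cohomology}

Let $C$ be a completed algebraic closure of $K$. There is a flat, Galois-invariant and $\varphi$-equivariant map $\Lambda\to W(C)$. For $K=k((t))$ it sends $t$ to $[t]$.

\begin{proof}[Proof of Theorem~\ref{thm:applications}(iii)]
The base change map
\[
R\Gamma_\cris(X/\Lambda)\otimes_\Lambda W(C)\to R\Gamma_\cris(X_C/W(C))
\]
is a map of perfect complexes. It is a quasi-isomorphism modulo $p$, since coherent cohomology commutes with extension of the ground field. Hence $H^i_\dagger(X)\otimes W(C)=H^i_\cris(X_C/W(C))$.

Let $A$ be a chart of $X_C$. The PD map $D(A,A)\to W(A)$, $x_a\mapsto[a]$, gives a functorial $\varphi$-equivariant map $\DR(A,A)\to W(A)$. Modulo $p$, both sides surject onto $A$, and $\varphi$ kills both kernels. So the map induces a quasi-isomorphism on the fibers of $\varphi-1$.

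By Artin--Schreier--Witt theory, the fiber of $\varphi-1$ on $W(A)$ is $R\Gamma_\et(\Sp A,\Z_p)$. Gluing, we find that $R\Gamma_\et(X_C,\Z_p)$ is the fiber of $\varphi-1$ on $R\Gamma_\cris(X_C/W(C))$. Since $C$ is algebraically closed, $\varphi-1$ is surjective on every finite $W(C)$-module with a semilinear endomorphism $\varphi$. The formula follows, and it is Galois-equivariant by functoriality.
\end{proof}

\begin{corollary}
Let $K=k((t))$. If $\dim H^i_\et(X_C,\Q_p)$ equals the rank of $H^i_\cris(X/\Lambda)$, then inertia acts on $H^i_\et(X_C,\Q_p)$ through a finite quotient.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:applications}(iii), $H^i_\dagger(X)[1/p]$ is then a unit-root $(\varphi,\nabla)$-module over $\Lambda^\dagger[1/p]$, and $H^i_\et(X_C,\Q_p)$ is its Galois representation. Tsuzuki \cite{Tsu98} proved that the representation attached to such a module has finite image on inertia.
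\end{proof}

\end{document}
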